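\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{tm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lm}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{df}{Definition}[section]
\newtheorem{ap}{Assumption}[section]
\newtheorem{rk}{Remark}[section]
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\DD}{\mathcal D}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Var}{\operatorname{Var}}

\title{Finite element approximations for the $\Phi^4_3$ measure\\ on unstructured meshes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study piecewise linear finite element approximations of the $\Phi^4$ measure on a closed three dimensional Riemannian manifold. The coupling constant is arbitrary and the meshes are only required to be quasi-uniform. With one-loop and two-loop counterterms computed vertex by vertex, the discrete measures and all their correlation functions are shown to converge at an algebraic rate. The limit does not depend on the meshes and inherits the symmetries of the manifold. This proves the quantum finite element conjecture of Brower and collaborators for linear simplicial elements in dimension three.

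\medskip\noindent
\emph{Keywords:} $\Phi^4_3$ measure, renormalization, unstructured mesh, piecewise constant approximation, finite element approximation.
\end{abstract}

\section{Introduction}

Nonperturbative computations in quantum field theory and in the theory of phase transitions are usually carried out on a cubic lattice. Some problems, however, are naturally posed on curved spaces, radial quantization being a well known example. Such spaces do not carry arbitrarily fine regular lattices, and one is led to finite elements on irregular triangulations. For a classical field equation the irregularity disappears as the mesh is refined. For a random field it need not disappear, because ultraviolet divergences depend on the local shape of the mesh.

The basic model in which this question arises is the $\Phi^4_3$ measure. Let $M$ be a smooth, closed, connected Riemannian manifold of dimension three, let $\lambda>0$, and let $\alpha:M\to\R$ be Lipschitz continuous. The measure is formally given by
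\begin{align}\label{formal}
\nu(d\phi)\propto\exp\Big(-\int_M \tfrac12|\nabla\phi|^2+\tfrac12\phi^2+\lambda\phi^4+(\alpha-\infty)\phi^2\Big)d\phi ,
\end{align}
where $\infty$ stands for a divergent counterterm. It describes the equilibrium of the renormalized stochastic Allen--Cahn equation with space-time white noise.

Our aim is to prove the convergence of the finite element version of \eqref{formal},
\begin{align}\label{nuh}
\nu_h(d\phi)\propto\exp\Big(-\tfrac12\DD(\phi,\phi)-\sum_{x\in V}m_x\big[\tfrac12\phi^2+\lambda\phi^4+(\alpha-6\lambda c+48\lambda^2b)\phi^2\big](x)\Big)\prod_{x\in V}d\phi(x).
\end{align}
Here $V$ is the vertex set of a triangulation of size $h$, $\DD$ is the stiffness form of linear elements and $m_x$ are the lumped masses. In terms of the discrete Green's function $G_1$ of $1-\Delta$, the counterterms are
\begin{align}\label{counter}
c(x)=G_1(x,x),\qquad b(x)=\sum_{y\in V}m_yG_1(x,y)^3 .
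\end{align}
Adding such vertex dependent terms to a finite element action is the \emph{quantum finite element} method of Brower et al.\ (2018, 2021). They conjectured, with support from perturbation theory and Monte Carlo simulations, that these finitely many perturbative corrections suffice to reach the nonperturbative continuum theory. We prove this for \eqref{nuh} and every $\lambda>0$: there is a measure $\nu$, independent of the meshes, whose correlation functions differ from those of $\nu_h$ by $\mathcal O(h^\eta)$ with an absolute constant $\eta>0$ (Theorem \ref{main}).

In flat space the construction of $\Phi^4_3$ goes back to Glimm \& Jaffe (1973) and Feldman (1974). Its approximation on the cubic lattice was studied by Park (1975), Brydges et al.\ (1983) and Gubinelli \& Hofmanov\'a (2021), and that of the dynamics by Hairer \& Matetski (2018) and Zhu \& Zhu (2018). Martin \& Perkowski (2019) developed paracontrolled calculus on Bravais lattices. The framework of Erhard \& Hairer (2019) admits more general discretizations, but takes the bounds on the renormalized stochastic terms as an input. On manifolds, Bailleul et al.\ (2023) constructed the measure and Hairer \& Singh (2023) treated the dynamics, in both cases by continuum regularizations. We know of no earlier convergence theorem for $\Phi^4_3$ on unstructured meshes, even on the flat torus and for small $\lambda$.

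Three obstacles separate \eqref{nuh} from the cubic lattice: (i) there is no translation invariance, hence no Fourier analysis; (ii) the off-diagonal entries of the stiffness matrix may have either sign, so the maximum principle and the correlation inequalities are lost; (iii) the limit is not expected to have a density with respect to the free field, so it cannot be reached by passing to the limit in the Gibbs weight.

Our two-step strategy resembles the one that Cao et al.\ (2018) used for a semilinear elliptic equation with rough fractional noise. They replace the noise by its cell averages and control the resulting error by an It\^o isometry and an energy estimate. They then apply classical finite element estimates to the regularized problem, whose norms blow up only like a power of the regularization parameter. We also drive the discrete field by cell averages of a noise and pass through a regularized problem, but we place it at a scale $1/N$ much coarser than $h$. The finite element step then costs a power of $N$ and gains a power of $h$.

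The regularization step has to be uniform in the mesh, and here the monotone type condition of Cao et al.\ (2018) fails, because $c$ is of order $h^{-1}$. In its place we use an energy estimate based on the variational method of Barashkov \& Gubinelli (2020). We need only the simplest part of their change of drift, since we allow a loss of powers of $\log(1/h)$. This loss is recovered by showing that the renormalized interaction solves the flow equation of Polchinski (1984) up to a constant and an error that gains a power of the scale. The resolvent decomposition along which we run the flow was used for $\Phi^4$ by Bauerschmidt \& Dagallier (2024).

Section \ref{sec2} formulates the discrete problem and proves the energy estimate. Section \ref{sec3} bounds the regularization error. Section \ref{sec4} bounds the finite element error of the regularized problem and derives the main result. Section \ref{sec5} contains concluding remarks.

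The following notation is used throughout. The distance on $M$ is $d$, and
\[
L=\log(1/h),\qquad \rho(x,y)=(d(x,y)+h)^{-1}.
\]
Constants $C$ and $\delta>0$ may depend on $M$, $\lambda$, $\alpha$ and the mesh constant $C_0$ below, but not on $h$, on scales or on vertices. For a random variable $\Xi$ and a number $\sigma>0$ we write $\Xi\prec\sigma$ if $\|\Xi\|_{L^p(\PP)}\le C_pL^{C_p}\sigma$ for every $p<\infty$. For probability measures on $H^{-1}(M)$ we set
\[
\dist(\mu,\mu')=\inf\E\big[1\wedge\|\phi-\phi'\|_{H^{-1}}\big],
\]
the infimum being over all couplings. This metric is complete, induces weak convergence, and is bounded by the total variation distance.

\section{Formulation and stability of the problem}\label{sec2}

In this section we define the discrete and the regularized measures, decompose the discrete free field into scales, and prove an a priori estimate.

\begin{ap}\label{ap}
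For every small $h>0$ we are given a triangulation of $M$ with the following properties.
\begin{enumerate}
\item Each element is the image of a Euclidean tetrahedron $\tau$, of diameter at most $C_0h$ and inradius at least $h/C_0$, under a $C^2$ diffeomorphism $F_\tau$.
\item The second derivatives of $F_\tau$ are bounded by $C_0$, and the pull-back of the metric of $M$ differs from the Euclidean metric by at most $C_0h$.
\item The barycentric coordinates of two elements agree on their intersection.
\end{enumerate}
\end{ap}

This covers all quasi-uniform meshes of a flat torus and radial projections of quasi-uniform polyhedra inscribed in $S^3$. Since $h$ need only be comparable to the mesh size, a sequence of successive refinements provides such a family.

For $v\in\R^V$ let $Iv$ be the piecewise linear function on $M$ with nodal values $v$. Let $\bar v$ be the function equal to $v(x)$ on the barycentric dual cell $D_x$ of the vertex $x$. Define
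\[
m_x=\tfrac14\sum_{\tau:\,x\in F_\tau(\tau)}|\tau|,\qquad
\DD(v,w)=\sum_\tau\int_\tau\nabla(Iv\circ F_\tau)\cdot\nabla(Iw\circ F_\tau).
\]
We regard $m$ as a measure on $V$. The inner product and norm of $L^2(m)$ are $(\cdot,\cdot)$ and $\|\cdot\|$, the norm of $L^p(m)$ is $\|\cdot\|_p$, and kernels of operators on $\R^V$ are taken with respect to $m$. Put
\[
(-\Delta_hv,w)=\DD(v,w),\quad G_t=(t^2-\Delta_h)^{-1},\quad
\|v\|_E^2=\DD(v,v)+\|v\|^2,\quad \|v\|_{1,p}=\|Iv\|_{W^{1,p}(M)}.
\]
We write $H_n(z;\sigma)$ for the monic Hermite polynomials with variance $\sigma$, so that $H_2=z^2-\sigma$ and $H_4=z^4-6\sigma z^2+3\sigma^2$.

\begin{df}
The finite element measure $\nu_h$ is the probability measure \eqref{nuh}--\eqref{counter}. We identify it with its image in $H^{-1}(M)$ under $\phi\mapsto\bar\phi$.
\end{df}

\begin{df}\label{df-pv}
For $N\ge2$ let $X_N$ be the continuous centered Gaussian field on $M$ with covariance $\Gamma_N=(1-\Delta)^{-1}-(N^2-\Delta)^{-1}$. Set $\gamma^N(y)=\alpha(y)+48\lambda^2\int_M\Gamma_N(y,z)^3dz$ and
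\[
U^N=\int_M\lambda H_4\big(X_N(y);\Gamma_N(y,y)\big)+\gamma^N(y)H_2\big(X_N(y);\Gamma_N(y,y)\big)\,dy .
\]
The Pauli--Villars approximation $\mu_N$ of \eqref{formal} is the law of $X_N$ under $e^{-U^N}\PP/\E[e^{-U^N}]$.
\end{df}

We collect some elementary consequences of Assumption \ref{ap}. Distinct vertices are at distance at least $\delta h$, each vertex has at most $C$ neighbours, and $\operatorname{vol}(D_x)=(1+\mathcal O(h))m_x$. A ball of radius $r\le1$ around a vertex has $m$-measure comparable to $(r+h)^3$. Since $\DD$ is symmetric and vanishes on constants,
\begin{align}\label{edge}
\DD(v,w)=\sum_{\text{edges }xy}\kappa_{xy}(v(x)-v(y))(w(x)-w(y)),\qquad|\kappa_{xy}|\le Ch .
\end{align}
The norms $\|v\|_p$ and $\|Iv\|_{L^p}$ are uniformly equivalent, and so are $\|v\|_E$ and $\|v\|_{1,2}$. Sobolev's inequality and scaling on each element give
\begin{gather}
\|v\|_6+h^{1/2}\|v\|_\infty\le C\|v\|_E,\qquad\|\bar v-Iv\|_{L^p}\le Ch\|v\|_{1,p},\label{sob}\\
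\|v^2\|_{1,1}\le C\|v\|\,\|v\|_E,\qquad\|v^3\|_{1,1}\le C\|v\|_4^2\|v\|_E.\label{leib}
\end{gather}
Moreover, for $p=1,2$ and $r>0$,
\begin{align}\label{poin}
\iint_{d(x,y)\le r}|v(x)-v(y)|^p\,dm\,dm\le Cr^{3+p}\|v\|_{1,p}^p .
\end{align}
Indeed, the left side vanishes for $r<\delta h$. Otherwise \eqref{poin} follows from the same inequality for $Iv$ on $M$ and \eqref{sob}.

The noise will be discretized by the normalized cell averages
\[
Pf(x)=\big(m_x\operatorname{vol}(D_x)\big)^{-1/2}\int_{D_x}f,\qquad f\in L^2(M).
\]
Note that $PP^*$ is the identity of $L^2(m)$. The next lemma is the only finite element error estimate we need.

\begin{lm}\label{lm-fe}
Let $1\le t\le1/h$, $f\in L^2(M)$, $u=(t^2-\Delta)^{-1}f$ and $u_h=G_tPf$. Then for $x\in V$ and $y\in M$,
\begin{align}\label{fe}
|u_h(x)-u(y)|\le C(h+d(x,y))^{1/2}\|f\|_{L^2},\qquad |u_h(x)|+|u(y)|\le Ct^{-1/2}\|f\|_{L^2}.
\end{align}
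\end{lm}

\begin{proof}
Let $\|f\|_{L^2}=1$. Then $\|u\|_{H^j}\le Ct^{j-2}$ for $j=0,1,2$, so the inequalities of Morrey and Agmon give $\|u\|_{C^{1/2}}\le C$ and $\|u\|_{L^\infty}\le Ct^{-1/2}$. It remains to bound $e=u_h-w$, where $w=u|_V$.

The interpolation estimate $\|u-Iw\|_{L^2}+h\|u-Iw\|_{H^1}\le Ch^2$ and \eqref{sob} give $\|u-\bar w\|_{L^2}\le Ch/t$. Hence
\begin{gather*}
\Big|(Pf,e)-\int_Mf\,Ie\Big|+\Big|\DD(w,e)-\int_M\nabla u\cdot\nabla Ie\Big|\le Ch\|e\|_E,\\
t^2\Big|(w,e)-\int_Mu\,Ie\Big|\le Ch\big(t\|e\|+\|e\|_E\big).
\end{gather*}
Testing the equation for $u_h$ with $e$ and that for $u$ with $Ie$, we obtain
$\DD(e,e)+t^2\|e\|^2\le Ch(t\|e\|+\|e\|_E)$. Thus $\|e\|_E\le Ch$, and $\|e\|_\infty\le Ch^{1/2}$ by \eqref{sob}.
\end{proof}

We now split $G_1$ into scales. Let $T=2/h$ and
\[
\dot C_t=\begin{cases}2tG_t^2,&1\le t\le1/h,\\ hG_{1/h},&1/h<t\le T,\end{cases}
\qquad C_t=\int_1^t\dot C_s\,ds .
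\]
Then $C_t=G_1-G_t$ for $t\le1/h$, and $C_T=G_1$.

\begin{lm}
For $1\le t\le T$, $x,y\in V$ and $1\le p\le\infty$,
\begin{gather}
|\dot C_t(x,y)|\le Ce^{-\delta td(x,y)},\qquad|C_t(x,y)|\le\frac{Ct}{1+td(x,y)}\le C\rho(x,y),\label{ker}\\
\|\dot C_tv\|_p\le Ct^{-3}\|v\|_p,\qquad\|\dot C_tv\|_E\le Ct^{-2}\|v\|.\label{op}
\end{gather}
\end{lm}

\begin{proof}
The last bound follows from the spectral theorem. The second and third follow from the first, which we prove by the method of Combes \& Thomas (1973).

Let $t\le1/h$ and $\omega=e^{\epsilon td(\cdot,y)}$ with $\epsilon\le1$. By \eqref{edge},
\[
|\DD(\omega^{-1}v,\omega v)-\DD(v,v)|
=\Big|\sum_{\text{edges }zz'}\kappa_{zz'}\Big(2-\frac{\omega(z)}{\omega(z')}-\frac{\omega(z')}{\omega(z)}\Big)v(z)v(z')\Big|\le C\epsilon^2t^2\|v\|^2 .
\]
For a fixed small $\epsilon$ we get $(\omega(t^2-\Delta_h)\omega^{-1}v,v)\ge t^2\|v\|^2/2$, and therefore
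\begin{align}\label{ct}
\|\omega G_t\omega^{-1}v\|\le2t^{-2}\|v\| .
\end{align}
In particular $|G_{1/h}(x,y)|\le Ch^{-1}e^{-\epsilon d(x,y)/h}$, which settles the range $1/h<t\le T$.

For $t\le1/h$, Lemma \ref{lm-fe} with $f=P^*v$ gives $\|G_t(\cdot,y)\|\le Ct^{-1/2}$ and $|G_tv(x)-G_tv(z)|\le Cd(x,z)^{1/2}\|v\|$. Hence
\[
|\dot C_t(x,y)-\dot C_t(z,y)|\le C(td(x,z))^{1/2},
\]
and by symmetry the same holds in the second variable. Compare $\dot C_t(x,y)$ with its average over the balls of radius $r\le1/t$ around $x$ and $y$, and bound the average by \eqref{ct}. This yields
\[
|\dot C_t(x,y)|\le C(rt)^{1/2}+C(rt)^{-3}e^{-\epsilon td(x,y)} .
\]
The choice $rt=e^{-\epsilon td(x,y)/4}$ completes the proof.
\end{proof}

Let $B$ be a cylindrical Wiener process in $L^2(M)$, started at time $1$. Then $PB$ is a standard Brownian motion in $L^2(m)$; let $(\mathcal F_t)$ be its filtration. Define
\begin{align}\label{WY}
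W_t=\int_1^t\dot C_s^{1/2}P\,dB_s,\qquad
W_t^{[n]}(x)=H_n\big(W_t(x);C_t(x,x)\big),\qquad
Y_t=-4\lambda\int_1^t\dot C_sW_s^{[3]}ds .
\end{align}
Thus $\E[W_s(x)W_t(y)]=C_{s\wedge t}(x,y)$, and each $W^{[n]}$ is a martingale.

We use Wick's formula and hypercontractivity (see Janson, 1997). The latter states that a random variable $F$ in the sum of the Wiener chaoses of order at most $n$, with values in a Hilbert space, satisfies
\begin{align}\label{hyp}
\|F\|_{L^p(\PP)}\le p^{n/2}\|F\|_{L^2(\PP)},\qquad p\ge2.
\end{align}
Taking $p\ge L$, we see that the maximum of $Ch^{-6}$ such variables, each of $L^2(\PP)$ norm at most $\sigma$, is $\prec\sigma$. Together with \eqref{ker} and \eqref{op}, this gives for $n\le4$ and $1\le s\le t\le T$
\begin{align}\label{size}
\|W_t^{[n]}\|_\infty\prec t^{n/2},\qquad\|Y_t-Y_s\|_\infty\prec s^{-1/2},\qquad\|Y_s\|_E\prec s^{1/2}.
\end{align}
In particular $\|Y_t\|_\infty\prec1$.

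Piecewise constant approximations will take the place of Fourier analysis. By the construction of dyadic cubes in doubling metric spaces (Hyt\"onen \& Kairema, 2012), there are nested partitions $\mathcal P_0,\dots,\mathcal P_{k_*}$ of $V$, with $2^{-k_*}$ comparable to $h$, such that $\mathcal P_{k_*}$ consists of single vertices and each cell of $\mathcal P_k$ has diameter at most $C2^{-k}$ and measure at least $\delta2^{-3k}$. Let $\Pi_k$ denote averaging over the cells of $\mathcal P_k$. By \eqref{poin},
\begin{align}\label{pc}
\|v-\Pi_kv\|_p\le C2^{-k}\|v\|_{1,p},\qquad p=1,2 .
\end{align}

\begin{lm}\label{lm-pair}
Let $0<\theta\le1$, and let $F$ be a random field on $V$ with values in chaoses of bounded order such that $|\E[F(x)F(y)]|\le CL^C\rho(x,y)^{2\theta}$. Then there is $\Xi\prec1$ such that
\[
|(F,v)|\le\Xi\,\|v\|_1^{1-\theta}\|v\|_{1,1}^\theta,\qquad\forall\ v\in\R^V .
\]
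\end{lm}

\begin{proof}
Since $2\theta<3$, the average of $F$ over a cell of $\mathcal P_k$ has second moment at most $CL^C2^{2k\theta}$. Hence $\|\Pi_kF\|_\infty\prec2^{k\theta}$. With $\Pi_{-1}=0$, \eqref{pc} gives
\[
|(F,v)|=\Big|\sum_{k=0}^{k_*}\big(\Pi_kF,(\Pi_k-\Pi_{k-1})v\big)\Big|
\le C\sum_{k=0}^{k_*}\|\Pi_kF\|_\infty\min\big(\|v\|_1,2^{-k}\|v\|_{1,1}\big).
\]
As $k_*\le CL$, we may take $\Xi=C\sum_k2^{-k\theta}\|\Pi_kF\|_\infty$.
\end{proof}

\begin{lm}\label{lm-cov}
Uniformly in $t\le T$, the field $W_t$ satisfies the hypothesis of Lemma \ref{lm-pair} with $\theta=1/2$. The fields $W_t^{[2]}$, $W_tY_t$, $W_tY_t^2$ and $W_t^{[2]}Y_t$ satisfy it with $\theta=1$.
\end{lm}

\begin{proof}
For $W_t$ and $W_t^{[2]}$ this follows from \eqref{ker}. Fix $x,y$, write $\rho=\rho(x,y)$, and drop the index $t$ from $W$ and $Y$. Note that $\rho$ is bounded below. Let $\partial_x$ be the Cameron--Martin derivative associated with $W_t(x)$, so that $\partial_xW_s(z)=C_s(x,z)$ for $s\le t$. Gaussian integration by parts gives, for $\Psi=Y(x)^nY(y)^n$,
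\begin{align}
\E[W(x)W(y)\Psi]&=C_t(x,y)\E[\Psi]+\E[\partial_x\partial_y\Psi],\label{ibp1}\\
\E[W^{[2]}(x)W^{[2]}(y)\Psi]&=2C_t(x,y)^2\E[\Psi]+4C_t(x,y)\E[\partial_x\partial_y\Psi]+\E[\partial_x^2\partial_y^2\Psi].\label{ibp2}
\end{align}
The derivative $\partial_x^i\partial_y^jY(x)$ vanishes if $i+j>3$. Otherwise it is a constant multiple of
\[
\int_1^t\int\dot C_s(x,z)C_s(x,z)^iC_s(y,z)^jW_s^{[3-i-j]}(z)\,dm(z)\,ds ,
\]
whose $L^p(\PP)$ norm is at most $C_p\int_1^ts^{(i+j-3)/2}(1+sd(x,y))^{-j}ds$ by \eqref{ker}. Since $(1+sd(x,y))^{-1}\le2\rho/s$, we find
\[
\partial_x^i\partial_y^jY(x)\prec1\quad\text{if }i+j\le1,\qquad
\partial_x^i\partial_y^jY(x)\prec\rho\quad\text{if }j\ge1 .
\]
The same holds with $x$ and $y$ exchanged.

Expand \eqref{ibp1} with $n=1,2$ and \eqref{ibp2} with $n=1$ by the Leibniz rule. H\"older's inequality bounds every term by $CL^C\rho^2$, except for $\E[\partial_x^2Y(x)\,\partial_y^2Y(y)]$. For this term put
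\begin{align}\label{kt}
k_s(x,z)=\dot C_s(x,z)C_s(x,z)^2,\qquad\text{so that}\quad|k_s(x,z)|\le Cs^2e^{-\delta sd(x,z)} .
\end{align}
Then $\partial_x^2Y(x)=-24\lambda\int_1^t\int k_s(x,z)W_s(z)\,dm(z)\,ds$. By \eqref{ker} and the triangle inequality,
\[
|C_{s\wedge s'}(z,z')|\le C\rho\,(1+sd(x,z))(1+s'd(y,z')).
\]
The remaining term is therefore at most $C\rho\,(\int_1^ts^{-1}ds)^2\le CL^2\rho$.
\end{proof}

Next we introduce the interaction at scale $t$. Writing $\phi^{[n]}(x)=H_n(\phi(x);C_t(x,x))$, set
\begin{align}\label{Ut}
b_t(x)=\int C_t(x,y)^3dm(y),\qquad\gamma_t=\alpha+48\lambda^2b_t,\qquad
U_t(\phi)=\lambda(\phi^{[4]},1)+(\gamma_t,\phi^{[2]}).
\end{align}
By \eqref{ker} we have $|\gamma_t|\le C\log(2t)$ and $U_t\ge-Ct^2$. Define
\[
\Q_t=e^{-U_t(W_t)}\PP\big/\E[e^{-U_t(W_t)}],
\]
and let $\nu_{h,t}$ be the law of $\overline{W_t}$ under $\Q_t$. Since $C_T=G_1$, we have $\nu_{h,T}=\nu_h$.

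For $v\in L^2([1,t];L^2(m))$ put $|v|_t^2=\int_1^t\|v_s\|^2ds$ and $K_s^v=\int_1^s\dot C_r^{1/2}v_r\,dr$. The Cauchy--Schwarz inequality gives $|(K^v_s-K^v_{s'},w)|^2\le|v|_t^2\,(w,(C_s-C_{s'})w)$ for $s'\le s\le t$. As $C_s\le G_1$, it follows that
\begin{align}\label{KE}
\|K_s^v\|_E\le|v|_t .
\end{align}
The following theorem says that, up to logarithms, $W$ behaves under $\Q_t$ as $W+Y$ does under $\PP$, plus a function of bounded energy.

\begin{tm}\label{apriori}
Let Assumption \ref{ap} hold and $1\le t\le T$. Let $F$ be a measurable function on $C([1,t];\R^V)$. Suppose there is $\Xi\prec1$ such that, almost surely,
\[
|F(W+Y+K^v)|\le\Xi\,(1+|v|_t)^6,\qquad\forall\ v\in L^2([1,t];L^2(m)).
\]
Then $\|F(W)\|_{L^p(\Q_t)}\le C_pL^{C_p}$ for every $p<\infty$.
\end{tm}

\begin{proof}
We use the formula of Bou\'e \& Dupuis (1998), as extended by \"Ust\"unel (2014). If $\Theta$ is measurable and bounded below and $\E[\Theta(W)^2]<\infty$, then
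\begin{align}\label{bd}
-\log\E[e^{-\Theta(W)}]=\inf_u\E\big[\Theta(W+K^u)+\tfrac12|u|_t^2\big],
\end{align}
where $u$ runs over progressively measurable processes with $\E[|u|_t^2]<\infty$.

Write $u_s=-4\lambda\dot C_s^{1/2}W_s^{[3]}+v_s$, so that $K^u=Y+K^v$. Since $W^{[3]}$ is a martingale,
\[
\E\big[4\lambda(W_t^{[3]},K_t^u)+\tfrac12|u|_t^2\big]
=\tfrac12\E[|v|_t^2]-8\lambda^2\E\int_1^t\|\dot C_s^{1/2}W_s^{[3]}\|^2ds .
\]
Let $K=K_t^v$. The binomial formula for Hermite polynomials now gives
\begin{align}\label{cost}
\E\big[U_t(W_t+K_t^u)+\tfrac12|u|_t^2\big]=e_t+\E\big[\lambda\|K\|_4^4+\tfrac12|v|_t^2+\mathcal E(K)\big],
\end{align}
where $e_t\in\R$ is the value of the left side for $v=0$ and, with the index $t$ dropped,
\begin{align*}
\mathcal E(K)={}&\big(12\lambda W^{[2]}Y+12\lambda WY^2+2\gamma W,K\big)+\big(6\lambda W^{[2]}+12\lambda WY,K^2\big)+4\lambda(W,K^3)\\
&+\lambda\big(\|Y+K\|_4^4-\|Y\|_4^4-\|K\|_4^4\big)+(\gamma,2YK+K^2).
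\end{align*}

Put $\Lambda=1+\|K\|_4^4+\|K\|_E^2$. By \eqref{leib},
\[
\|K\|_{1,1}+\|K^2\|_{1,1}+\|K^3\|_1\le C\Lambda^{3/4},\qquad\|K^3\|_{1,1}\le C\Lambda .
\]
We bound the first line of $\mathcal E(K)$ by Lemmas \ref{lm-pair} and \ref{lm-cov}, using $\theta=1/2$ for $(W,K^3)$ and $\theta=1$ for the other terms. The field $\gamma W$ is admissible because $|\gamma|\le CL$. We bound the second line by H\"older's inequality and $\|Y\|_\infty\prec1$. With Young's inequality this yields $\Xi_1,\Xi_2\prec1$, independent of $K$, such that
\begin{align}\label{absorb}
|\mathcal E(K)|\le\Xi_1\Lambda^{7/8}\le\Xi_2+\lambda\|K\|_4^4+\tfrac14\|K\|_E^2 .
\end{align}

Let $f_n=\min(|F|^{1/6},n)$. By hypothesis, $f_n(W+K^u)\le\Xi_3+\frac14|v|_t^2$ with $\Xi_3=\Xi^{1/6}+\Xi^{1/3}$. From \eqref{KE}--\eqref{absorb} we obtain
\[
-\log\E[e^{f_n(W)-U_t(W_t)}]\ge e_t-\E[\Xi_2+\Xi_3].
\]
On the other hand, the choice $v=0$ gives $-\log\E[e^{-U_t(W_t)}]\le e_t$. Subtracting and letting $n\to\infty$, we get $\E_{\Q_t}[\exp(|F(W)|^{1/6})]\le\exp(CL^C)$. Thus $\Q_t(|F(W)|^{1/6}>CL^C+z)\le e^{-z}$ for all $z>0$, which proves the theorem.
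\end{proof}

\section{Error estimates of Pauli--Villars approximations}\label{sec3}

In this section we compare $\nu_h$ with $\nu_{h,N}$ on the same mesh. It\^o's formula shows that
\begin{align}\label{ito}
e^{-U_t(W_t)}+\int_1^te^{-U_s(W_s)}R_s(W_s)\,ds
\end{align}
is a local martingale, where
\[
R_t(\phi)=(\dot\gamma_t,\phi^{[2]})-\tfrac12\big(\nabla U_t(\phi),\dot C_t\nabla U_t(\phi)\big),\qquad
\nabla U_t(\phi)=4\lambda\phi^{[3]}+2\gamma_t\phi .
\]
It is a true martingale, because $U_t$ is a polynomial that is bounded below. We shall prove that $R_t$ is constant up to an error that is integrable in $t$. This requires a decorrelation estimate.

Let $1\le s\le t\le T$. We call a random field \emph{$s$-local of size $\sigma$} if it has the form
\[
F(x)=\sum_{y,z\in V}\pi_x(y,z)\,p_{xyz}\Big(\frac{W_t(x)}{\sqrt t},\frac{W_t(y)}{\sqrt t},\frac{W_s(z)}{\sqrt s}\Big),
\]
where the $p_{xyz}$ are polynomials of degree at most $8$ with coefficients bounded by $C$, and the numbers $\pi_x(y,z)$ satisfy
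\[
\sum_{y,z}|\pi_x(y,z)|\big(1+sd(x,y)+sd(x,z)\big)^3\le C\sigma .
\]
We call $F$ \emph{even} if the polynomials contain only monomials of even total degree. By \eqref{ker}, sizes are found by counting powers: $W_t^{[n]}$ contributes $t^{n/2}$, and the operator $\dot C_t$ contributes $t^{-3}$.

\begin{lm}\label{lm-loc}
Let $F$ be $s$-local of size $\sigma$, and let $F_j$ be its component in the $j$th chaos. Then
\[
|\E[F_j(x)F_j(x')]|\le C\sigma^2(1+sd(x,x'))^{-\min(j,3)} .
\]
If $F$ is even, then $\Var\,(F,1)\le C\sigma^2s^{-2}$.
\end{lm}

\begin{proof}
The $j$th chaos component of each polynomial is a combination, with bounded coefficients, of Wick monomials of degree $j$. The covariance of two such monomials is a sum of $j!$ products of $j$ covariances between their arguments. By \eqref{ker}, two arguments located at $y$ and $y'$ have covariance at most
\[
\frac C{1+sd(y,y')}\le C\min\Big(1,\frac{(1+sd(x,y))(1+sd(x',y'))}{1+sd(x,x')}\Big)
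\]
in absolute value. Summing against $|\pi_x|$ and $|\pi_{x'}|$ proves the first claim. If $F$ is even then $F_1=0$, and the second claim follows from $\iint(1+sd)^{-2}dm\,dm\le Cs^{-2}$.
\end{proof}

The next estimate is where the precise form of the two-loop counterterm is used.

\begin{prop}\label{residual}
For $1\le t\le T$ there are a number $r_t$ and a random variable $\Xi\prec1$ such that
\begin{align}\label{res0}
|R_t(W_t+Y_t+K)-r_t|\le\Xi\,t^{-15/14}(1+\|K\|_E)^6,\qquad\forall\ K\in\R^V .
\end{align}
\end{prop}

\begin{proof}
Write $W=W_t$ and $Z=Y_t+K$. Below, $\Xi$ denotes various random variables $\prec1$ that do not depend on $K$. By \eqref{sob} and \eqref{size}, $\|Z\|_6\le\Xi(1+\|K\|_E)$. Split $R_t=\lambda^2S+S'$, where
\begin{align*}
S(\phi)&=48(\dot b_t,\phi^{[2]})-8(\phi^{[3]},\dot C_t\phi^{[3]}),\\
S'(\phi)&=-8\lambda\big(\phi^{[3]},\dot C_t(\gamma_t\phi)\big)-2\big(\gamma_t\phi,\dot C_t(\gamma_t\phi)\big).
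\end{align*}
Here $\dot b_t(x)=3\int k_t(x,y)\,dm(y)$ with the symmetric kernel \eqref{kt}, so $|\dot b_t|\le C/t$. We also use the seminorm
\[
[v]^2=t\iint|k_t(x,y)|\,|v(x)-v(y)|^2dm\,dm .
\]
By \eqref{kt} and \eqref{poin}, applied with $r=1/t,2/t,\dots$,
\begin{align}\label{semi}
[v]\le C\min\big(\|v\|,t^{-1}\|v\|_E\big).
\end{align}

\emph{Step 1: expansion in $Z$.} We have
\[
S(W+Z)=S(W)+(g,Z)+q(Z,Z)+(\text{terms of degree at least three in }Z),
\]
where
\begin{align*}
g&=96\,\dot b_tW-48\,W^{[2]}\,\dot C_tW^{[3]},\\
q(v,w)&=48(\dot b_t,vw)-72\big(W^{[2]}v,\dot C_t(W^{[2]}w)\big)-48\big(W\,\dot C_tW^{[3]},vw\big).
\end{align*}
For $0\le i,j\le3$, \eqref{op} and \eqref{size} give
\[
\big|\big(W^{[3-i]}Z^i,\dot C_t(W^{[3-j]}Z^j)\big)\big|\le\Xi\,t^{-(i+j)/2}\|Z\|_6^{i+j}.
\]
So the terms of degree at least three are bounded by $\Xi t^{-3/2}(1+\|K\|_E)^6$. The same bound holds for $S'(W+Z)-S'(W)$, each term of which has degree at most three in $W$. Finally, $S'(W)=(F,1)$ for an even $t$-local field $F$ of size $L^2/t$. Hence $S'(W)-\E[S'(W)]\prec t^{-2}$ by Lemma \ref{lm-loc} and \eqref{hyp}.

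\emph{Step 2: the terms of degree zero and one.} Let $\|g\|_*=(g,G_1g)^{1/2}$ be the norm dual to $\|\cdot\|_E$. We claim that
\begin{align}\label{gstar}
\E[\|g\|_*^2]\le Ct^{-3}.
\end{align}
Decompose $g=g_1+g_3+g_5$ into chaoses. The first chaos component of $W^{[2]}(x)W^{[3]}(y)$ is $6C_t(x,y)^2W(y)$. Therefore
\[
g_1(x)=288\int k_t(x,y)\big(W(x)-W(y)\big)dm(y).
\]
By the symmetry of $k_t$ and \eqref{semi},
\[
|(g_1,v)|=288\Big|\iint k_t(x,y)W(x)\big(v(x)-v(y)\big)dm\,dm\Big|
\le Ct^{-1}\|W\|\,[v]\le Ct^{-2}\|W\|\,\|v\|_E .
\]
Thus $\E[\|g_1\|_*^2]\le Ct^{-3}$. The field $g$ is $t$-local of size $t^{-1/2}$. For $j=3,5$, Lemma \ref{lm-loc} and $|G_1|\le C\rho$ give
\[
\E[\|g_j\|_*^2]\le Ct^{-1}\iint\rho\,(1+td)^{-3}dm\,dm\le Ct^{-3}.
\]
This proves \eqref{gstar}.

Since $g=\nabla S(W)$ and $C_t\le G_1$, the Gaussian Poincar\'e inequality gives $\Var S(W)\le\E[\|g\|_*^2]$. Hence $S(W)-\E[S(W)]\prec t^{-3/2}$. By \eqref{gstar}, \eqref{hyp} and \eqref{size},
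\[
|(g,Y_{\sqrt t}+K)|\le\Xi\,t^{-3/2}\big(t^{1/4}+\|K\|_E\big).
\]
The rest of $(g,Z)$ is
\[
\zeta=(g,Y_t-Y_{\sqrt t})=-4\lambda\int_{\sqrt t}^t\big(g\,\dot C_sW_s^{[3]},1\big)ds .
\]
The field $g\,\dot C_sW_s^{[3]}$ is even and $s$-local of size $t^{-1/2}s^{-3/2}$. By Lemma \ref{lm-loc}, the standard deviation of $\zeta$ is at most $Ct^{-1/2}\int_{\sqrt t}^ts^{-5/2}ds$. Hence $\zeta-\E[\zeta]\prec t^{-5/4}$.

\emph{Step 3: the quadratic term.} Let $s=t^{1/7}$, and choose $k$ with $2^k$ comparable to $s$. Write $Z=(Y_s+K)+(Y_t-Y_s)$. Then \eqref{pc}, \eqref{semi} and \eqref{size} give
\begin{align}\label{Zreg}
\|Z-\Pi_kZ\|+[Z]\le Cs^{-1}\|Y_s+K\|_E+C\|Y_t-Y_s\|\le\Xi\,t^{-1/14}(1+\|K\|_E).
\end{align}
Let $q_0$ be the deterministic bilinear form obtained by taking the expectation of the coefficients of $q$, and let $q_1=q-q_0$. For $v\in\R^V$,
\[
q_0(v,v)=144\iint k_t(x,y)\big(v(x)^2-v(x)v(y)\big)dm\,dm=72\iint k_t(x,y)\big(v(x)-v(y)\big)^2dm\,dm .
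\]
Consequently
\[
|q_0(Z,Z)|\le72\,t^{-1}[Z]^2\le\Xi\,t^{-8/7}(1+\|K\|_E)^2 .
\]
By \eqref{op} and \eqref{size}, $|q_1(v,w)|\le\Xi t^{-1}\|v\|\|w\|$ for all $v,w$. So \eqref{Zreg} also yields
\[
|q_1(Z,Z)-q_1(\Pi_kZ,\Pi_kZ)|\le\Xi\,t^{-15/14}(1+\|K\|_E)^2 .
\]
For cells $J,J'\in\mathcal P_k$ we have $q(1_J,1_{J'})=(F,1)$, where $F$ is even and $t$-local of size $1/t$. Lemma \ref{lm-loc} therefore gives $\max_{J,J'}|q_1(1_J,1_{J'})|\prec t^{-2}$. The averages $Z_J$ of $Z$ over the cells satisfy $\sum_J|Z_J|\le Cs^3\|Z\|_1$, and thus
\[
|q_1(\Pi_kZ,\Pi_kZ)|\le\Xi\,t^{-2}s^6\|Z\|_1^2\le\Xi\,t^{-8/7}(1+\|K\|_E)^2 .
\]

The three steps prove \eqref{res0} with $r_t=\E[R_t(W)]+\lambda^2\E[\zeta]$.
\end{proof}

\begin{tm}\label{reg}
Let Assumption \ref{ap} hold. For $1\le N\le1/h$ and $p<\infty$,
\begin{gather}
\dist(\nu_h,\nu_{h,N})\le CL^CN^{-1/14},\label{reg0}\\
\int\|\phi\|_{H^{-1}}^p\,\nu_h(d\phi)\le C_pL^{C_p}.\label{mom}
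\end{gather}
\end{tm}

\begin{proof}
Let $A\in\mathcal F_N$. Since \eqref{ito} is a martingale, $t\mapsto\Q_t(A)$ is absolutely continuous on $[N,T]$, and for almost every $t$
\[
\frac d{dt}\Q_t(A)=-\E_{\Q_t}\big[(1_A-\Q_t(A))(R_t(W_t)-r_t)\big].
\]
Proposition \ref{residual}, \eqref{KE} and Theorem \ref{apriori} give $\E_{\Q_t}[|R_t(W_t)-r_t|]\le CL^Ct^{-15/14}$. Integrating in $t$, we find
\begin{align}\label{tv}
\sup_{A\in\mathcal F_N}|\Q_T(A)-\Q_N(A)|\le CL^CN^{-1/14}.
\end{align}

It remains to compare $W_T$ with $W_N$ under $\Q_T$. The Green's function of $1-\Delta$ on $M$ is bounded by $C/d$. Hence, by \eqref{ker},
\[
\E\big[\|\overline{W_T}-\overline{W_N}\|_{H^{-1}}^2\big]
\le C\int_N^T\iint_{M\times M}\frac{e^{-\delta sd(y,z)}}{d(y,z)}\,dy\,dz\,ds\le\frac CN .
\]
Moreover $\|Y_T-Y_N\|_\infty\prec N^{-1/2}$, and $\|K_T^v-K_N^v\|\le|v|_T/N$ because $C_T-C_N=G_N\le N^{-2}$. So Theorem \ref{apriori} applies to $F(w)=N^{1/2}\|\overline{w_T}-\overline{w_N}\|_{H^{-1}}$ and gives
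\begin{align}\label{tail}
\E_{\Q_T}\big[\|\overline{W_T}-\overline{W_N}\|_{H^{-1}}^p\big]\le C_pL^{C_p}N^{-p/2}.
\end{align}
Estimates \eqref{tv} and \eqref{tail} imply \eqref{reg0}. Since $W_1=0$, \eqref{tail} with $N=1$ is \eqref{mom}.
\end{proof}

\section{Finite element approximations}\label{sec4}

The measure $\nu_{h,N}$ is the finite element approximation of the regularized measure $\mu_N$. We estimate this error first, and then combine it with Theorem \ref{reg}.

\begin{tm}\label{fem}
Let Assumption \ref{ap} hold. For $2\le N\le2h^{-1/20}$,
\[
\dist(\nu_{h,N},\mu_N)\le Ch^{1/2}N^9 .
\]
\end{tm}

\begin{proof}
We realize both Gaussian fields as stochastic convolutions of the same noise:
\[
X_N=\int_1^N\sqrt{2s}\,(s^2-\Delta)^{-1}dB_s,\qquad W_N=\int_1^N\sqrt{2s}\,G_sP\,dB_s .
\]
For $y\in D_x$, the It\^o isometry and Lemma \ref{lm-fe} give
\begin{align}\label{conv}
\E[X_N(y)^2]+\E[W_N(x)^2]\le CN,\qquad\E\big[|X_N(y)-W_N(x)|^2\big]\le ChN^2 .
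\end{align}
It follows that $|\Gamma_N(y,y')-C_N(x,x')|\le Ch^{1/2}N^{3/2}$ for $y'\in D_{x'}$. Since $\operatorname{vol}(D_x)=(1+\mathcal O(h))m_x$, we deduce
\[
|\gamma^N(y)-\gamma_N(x)|\le Ch^{1/2}N^{7/2}\le C .
\]
The $n$th Wick power of a Wiener integral with kernel $f$ is the multiple integral of $f^{\otimes n}$. Hence, by \eqref{conv}, the $n$th Wick powers of $X_N(y)$ and $W_N(x)$ differ by at most $Ch^{1/2}N^{(n+1)/2}$ in $L^2(\PP)$ for $n\le4$. The difference $\Upsilon=U^N-U_N(W_N)$ therefore satisfies
\[
\|\Upsilon\|_{L^2(\PP)}\le Ch^{1/2}N^{9/2}.
\]

For $0\le\theta\le1$ let $\Q^\theta$ be the probability measure proportional to $\exp(-U_N(W_N)-\theta\Upsilon)\PP$. Both $U^N$ and $U_N(W_N)$ have mean zero and are bounded below by $-CN^2$. By Jensen's inequality, $d\Q^\theta/d\PP\le e^{CN^2}$. If $F$ lies in the chaoses of order at most four, \eqref{hyp} with $p=N^2$ gives
\begin{align}\label{change}
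\E_{\Q^\theta}[|F|]\le\big(e^{CN^2}\E[|F|^p]\big)^{1/p}\le CN^4\|F\|_{L^2(\PP)} .
\end{align}
For every event $A$ we have $|\frac d{d\theta}\Q^\theta(A)|\le\E_{\Q^\theta}[|\Upsilon|]$. So the total variation distance between $\Q^0$ and $\Q^1$ is at most $Ch^{1/2}N^{17/2}$. Applying \eqref{change} to the $L^2(M)$-valued variable $X_N-\overline{W_N}$, we also get
\[
\E_{\Q^0}\big[\|X_N-\overline{W_N}\|_{L^2}\big]\le Ch^{1/2}N^5 .
\]
The theorem follows, because $\nu_{h,N}$ is the law of $\overline{W_N}$ under $\Q^0$ and $\mu_N$ is the law of $X_N$ under $\Q^1$.
\end{proof}

We can now prove the main result. The existence of the continuum measure is part of the conclusion.

\begin{tm}\label{main}
Let Assumption \ref{ap} hold and let $\lambda>0$ be arbitrary.
\begin{enumerate}
\item As $N\to\infty$, the measures $\mu_N$ converge weakly to a probability measure $\nu$ on $H^{-1}(M)$. It depends only on the Riemannian manifold $M$, on $\lambda$ and on $\alpha$. It is invariant under every isometry of $M$ that preserves $\alpha$.
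\item The finite element measures satisfy
\begin{align}\label{main0}
\dist(\nu_h,\nu)\le Ch^{1/300}.
\end{align}
\item For every $n\ge1$ and $f_1,\dots,f_n\in H^1(M)$,
\begin{align}\label{main1}
\Big|\int\prod_{i=1}^n\langle\phi,f_i\rangle\,\nu_h(d\phi)-\int\prod_{i=1}^n\langle\phi,f_i\rangle\,\nu(d\phi)\Big|\le C_nh^{1/700}\prod_{i=1}^n\|f_i\|_{H^1}.
\end{align}
\end{enumerate}
\end{tm}

\begin{proof}
Let $N$ be large, $h=N^{-20}$ and $N\le N'\le2N$. Theorems \ref{reg} and \ref{fem} give
\begin{align}\label{tri}
\dist(\nu_h,\mu_{N'})\le CL^CN^{-1/14}+CN^{-1}\le CN^{-1/15}.
\end{align}
Hence $\dist(\mu_N,\mu_{N'})\le CN^{-1/15}$. Summing over dyadic scales, we see that $\mu_N$ has a limit $\nu$ and that $\dist(\mu_N,\nu)\le CN^{-1/15}$. Definition \ref{df-pv} involves no mesh and is invariant under the isometries that preserve $\alpha$. This proves the first assertion, and \eqref{tri} then gives \eqref{main0}.

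For the last assertion, consider a function $\Phi$ on $H^{-1}(M)$ with
\[
|\Phi(\phi)-\Phi(\psi)|\le C\big(1\wedge\|\phi-\psi\|_{H^{-1}}\big)\big(1+\|\phi\|_{H^{-1}}+\|\psi\|_{H^{-1}}\big)^n .
\]
Couple $\nu_h$ and $\nu_{h/2}$ according to \eqref{main0}. The Cauchy--Schwarz inequality and \eqref{mom} give
\[
\Big|\int\Phi\,d\nu_h-\int\Phi\,d\nu_{h/2}\Big|\le C_nL^{C_n}h^{1/600}\le C_nh^{1/700}.
\]
So the integrals of $\Phi$ along the sequence $h2^{-j}$ converge, and their limit is within $C_nh^{1/700}$ of $\int\Phi\,d\nu_h$. Applied to powers of $\|\phi\|_{H^{-1}}$, this shows that all moments are bounded along the sequence. By uniform integrability the limit is $\int\Phi\,d\nu$. Taking $\Phi=\prod_i\langle\phi,f_i\rangle$ with $\|f_i\|_{H^1}=1$ proves \eqref{main1}.
\end{proof}

\begin{rk}
On the flat unit torus, divide each cube of the lattice of spacing $h$ into the six Kuhn tetrahedra. Then $m_x=h^3$, $\Delta_h$ is the seven-point Laplacian, and \eqref{nuh} is the usual renormalized lattice model. So $\nu$ is the standard $\Phi^4_3$ measure, and Theorem \ref{main} shows that all quasi-uniform meshes lead to it. On $S^3$ with constant $\alpha$, the theorem shows that the full $O(4)$ symmetry is restored, even if the meshes have no symmetry.
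\end{rk}

\begin{rk}
The simulations of Brower et al.\ (2018, 2021) use variants of \eqref{nuh}, with circumcentric weights and product lattices. Our proof uses the discretization only through the elementary properties listed after Definition \ref{df-pv} and through Lemma \ref{lm-fe}. It applies to any variant with these properties, but we have verified them only for linear simplicial elements.
\end{rk}

\section{Conclusions}\label{sec5}

We have shown that linear finite elements with the counterterms \eqref{counter} approximate the $\Phi^4_3$ measure on a closed manifold, for every coupling constant and on arbitrary quasi-uniform meshes. The measures and their correlation functions converge at an algebraic rate. The proof passes through a regularized problem, and its only input from finite element error analysis is a first order energy estimate for a linear equation.

We have not tried to optimize the exponents in Theorem \ref{main}. Perturbation theory suggests that correlation functions of smooth test functions converge with order one, up to logarithms, and proving this remains open. On a curved manifold we characterized $\nu$ as the limit of the Pauli--Villars approximations, and did not compare it with the measure that Bailleul et al.\ (2023) obtain by stochastic quantization. Graded meshes and finite element approximations of the $\Phi^4_3$ dynamics are further natural problems.

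\end{document}
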